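# Finite L-packets and discrete parameters over local function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any connected reductive group over a local field of characteristic $p$, with no restriction on $p$. We prove that the local Langlands parametrization of Genestier–Lafforgue and Fargues–Scholze has finite fibres, and that it sends discrete series representations to discrete parameters. Both proofs rest on an exact formula expressing formal degrees as automorphic multiplicities. The same formula extends Kazhdan's counting identity on $\mathbb G_m$, in its automorphic form, from division algebras to split simply connected groups.

## 1. Introduction

Let $F$ be a local field of characteristic $p$, with Weil group $W_F$ and inertia group $I_F$. Let $G$ be a connected reductive $F$-group. Genestier–Lafforgue [GL] and Fargues–Scholze [FS] attach to each irreducible smooth complex representation $\pi$ of $G(F)$ a semisimple parameter
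$$\mathcal L(\pi):W_F\to{}^LG(\mathbb C).$$
The two constructions agree [LH] and are independent of the auxiliary prime $\ell$ [Sch]. We use finite Galois forms of L-groups.

Kazhdan [Ka] showed that the formal degree of a supercuspidal representation of $GL_n(F)$ is a weighted count of the extensions of its parameter to $\mathbb G_m$ that are tame at $\infty$. He asked for an analogue for other groups. His question presupposes two basic conjectures: L-packets are finite, and discrete series have discrete parameters. We prove both, by counting globalizations as he does.

**Theorem A.** *For every open subgroup $J\subset I_F$, the representations $\pi$ with $\mathcal L(\pi)$ trivial on $J$ lie in finitely many Bernstein components. Every fibre of $\mathcal L$ is finite.*

A parameter $\varphi:W_F\times SL_2\to{}^LG$ is *discrete* if its centralizer in $\hat G$ is finite modulo $Z(\hat G)^{W_F}$. Its semisimplification is $g\mapsto\varphi(g,\mathrm{diag}(|g|^{1/2},|g|^{-1/2}))$.

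**Theorem B.** *If $\pi$ is essentially square-integrable, then $\mathcal L(\pi)$ is the semisimplification of a discrete parameter.*

Gan–Harris–Sawin [GHS] and Li-Huerta [LH, Theorem B] lift $\mathcal L(\pi)$ to a parameter $\varphi_\pi$ of $W_F\times SL_2$. For essentially square-integrable $\pi$, it is the unique essentially tempered lift. For other $\pi$, it factors through a proper Levi subgroup by construction. Since discrete parameters are essentially tempered, we obtain:

**Corollary.** *The map $\pi\mapsto\varphi_\pi$ is finite-to-one, and $\pi$ is essentially square-integrable if and only if $\varphi_\pi$ is discrete.*

For the third result, let $G$ be split, simply connected and almost simple over $k=\mathbb F_q$. Normalize Haar measures so that the Steinberg representation has formal degree $d(\mathrm{St})=1$. Let $a$ run over the nonempty faces of a chamber of the building. Write $|a|$ for the dimension of $a$, $P_a$ for its stabilizer, and $P_a^+$ for the pro-$p$ radical of $P_a$. For an irreducible representation $\sigma$ of depth zero, put
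$$r(\sigma)=\sum_a(-1)^{|a|}\frac{\dim\sigma^{P_a^+}}{\operatorname{vol}P_a}.$$
This is the formal degree $d(\sigma)$ when $\sigma$ is square-integrable.

**Theorem C.** *For every irreducible supercuspidal representation $\pi$ of $G(k((t)))$,*
$$d(\pi)=\sum_\Pi m(\Pi)\,r(\Pi_\infty).$$
*Here $\Pi$ runs over the cuspidal representations of $G$ over $k(t)$ that have $\Pi_0\cong\pi$, are unramified on $\mathbb G_m$, and have depth zero at $\infty$. The integer $m(\Pi)$ is the cuspidal multiplicity.*

This is the analogue of [Ka, Claim 1.4]. We do not prove the Galois-theoretic form of Kazhdan's question, which would also require a formula for $m(\Pi)$.

**Previous results.** For $GL_n$ and its inner forms, Theorems A and B follow from the classical correspondence; see [FS, LH]. The best general result known to me is that of Cotner–Feng [CF], which also covers $p$-adic fields. They assume that $G$ is tamely ramified and that $p$ does not divide the order of the Weyl group. Under these assumptions they use Yu's construction to prove finiteness of fibres, depth preservation, and irreducibility of the parameters of non-singular supercuspidals.

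Theorem A removes both assumptions in characteristic $p$, and so applies where supercuspidals have not been classified. Theorem B was explicitly left open in [GHS, §1]. To my knowledge it is new for general $G$ even when $p$ is large.

**Method.** Section 3 shows that a discrete series $\pi$ occurs, at a fixed auxiliary level, with virtual multiplicity exactly proportional to $d(\pi)$. The argument extends Serre's treatment of unstable simplices in a tree [Se, II.2.9]. Related multiplicity formulas were derived by Gross [Gr], in characteristic $p$ under hypotheses on the trace formula.

Section 4 shows that these forms make up a positive proportion of all forms of a suitable type, while a single Hecke eigenvalue accounts for a vanishing proportion. (For tame supercuspidals, compare [KST].) An infinite packet would therefore produce too many local systems of bounded ramification.

Section 5 combines the multiplicity formula with Taylor–Wiles primes [TW, BHKT] to show that the semisimplified parameter of $\pi$ cannot be deformed. Section 6 proves Theorem C.

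## 2. Results used

We freely use the Bernstein decomposition and strong approximation. We also use that, for a semisimple group over a function field, the adelic quotient has finite volume and the cusp forms of a given level form a finite-dimensional space of compactly supported functions.

**(P1)** [FS, I.9.6] For tori, $\mathcal L$ is given by class field theory. It is compatible with character twists, products, Weil restriction and normalized parabolic induction. It is also compatible with pullback along homomorphisms inducing an isomorphism of adjoint groups. In particular, $\mathcal L(\pi)|_{I_F}$ depends only on the Bernstein component of $\pi$.

**(P2)** [VL, GL] Let $\Pi$ be a cuspidal representation of a semisimple group $\mathbf G$ over a function field $E$. Fix $\ell\ne p$ and $\iota:\overline{\mathbb Q}_\ell\cong\mathbb C$. There is a continuous semisimple $\rho_\Pi:\mathrm{Gal}_E\to{}^L\mathbf G(\overline{\mathbb Q}_\ell)$, unramified wherever $\mathbf G$ and $\Pi$ are. Its restriction at every place $x$ has semisimplification $\mathcal L(\Pi_x)$.

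**(P3)** Let $U$ be a smooth curve over $\mathbb F_q$.

- (a) Up to twists by characters $b^{\deg}$, there are finitely many irreducible $\ell$-adic local systems on $U$ of bounded rank and bounded Swan conductors [LL, EK].
- (b) Every irreducible local system is $\iota$-pure, and its determinant is a finite-order character times some $b^{\deg}$ [LL, De].
- (c) A compatible system of absolutely irreducible representations of $\pi_1(U)$ has absolutely irreducible reduction at almost all places of its coefficient field [BGP, §6.3].

Now let $G$ be semisimple and simply connected over a local field of characteristic $p$, with $a$ and $P_a$ as above. Write $\mathcal I$ for the Iwahori subgroup and $\mathcal I^+$ for its pro-$p$ radical.

For a finite-dimensional smooth representation $\tau$ of a compact open subgroup $K$, let $f_\tau$ be its character divided by $\operatorname{vol}K$, extended by zero. Thus $\operatorname{tr}(f_\tau\mid M)=\dim(M\otimes\tau)^K$ for admissible $M$.

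**(B1)** [SS, MS, Me] An irreducible $\pi$ has a projective resolution with terms $\bigoplus_{|a|=i}\text{c-Ind}_{P_a}^{G(F)}\pi_a$, where $\pi_a\subset\pi$ is finite-dimensional and $P_a$-stable. In depth zero one may take $\pi_a=\pi^{P_a^+}$. Put
$$f_\pi=\sum_a(-1)^{|a|}f_{\pi_a^\vee}.$$
Then $\operatorname{tr}\sigma(f_\pi)=\sum_i(-1)^i\dim\operatorname{Ext}^i(\pi,\sigma)$ for irreducible $\sigma$. This vanishes unless $\sigma$ and $\pi$ have the same cuspidal support. If $\pi$ is square-integrable, then
$$d(\pi)=f_\pi(1)=\sum_a(-1)^{|a|}\frac{\dim\pi_a}{\operatorname{vol}P_a}.\tag{1}$$

**(B2)** [Bo; BW, Ch. XI] Suppose $G$ is split and almost simple of rank $n$, and let $\mathbf 1$ be the trivial representation. Then $f_{\mathbf 1}(1)=(-1)^nd(\mathrm{St})$, and
$$d(\mathrm{St})^{-1}=\operatorname{vol}(\mathcal I)\sum_{y\in W_{\rm aff}}q^{-\operatorname{length}(y)},$$
where $q$ is the residue cardinality. For irreducible unitary $\sigma$, the trace $\operatorname{tr}\sigma(f_{\mathbf 1})$ is $1$ if $\sigma=\mathbf 1$, is $(-1)^n$ if $\sigma=\mathrm{St}$, and is $0$ otherwise.

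**(B3)** [Gi] Every finite $p$-subgroup of $G(F)$ lies in the unipotent radical of an $F$-parabolic subgroup. This uses that $G$ is simply connected and $[F:F^p]=p$.

## 3. An exact multiplicity formula

Let $\mathbf G$ be absolutely almost simple and simply connected over a function field $E$. Every such group over $F$ is a localization of such a $\mathbf G$ [LH, §1.1]. Put
$$G_x=\mathbf G(E_x),\qquad[\mathbf G]=\mathbf G(E)\backslash\mathbf G(\mathbb A),\qquad\mathcal A=C_c^\infty([\mathbf G]).$$

Fix a place $w$ at which $\mathbf G$ splits. Normalize the measure on $G_w$ by $d(\mathrm{St})=1$, and put $V=\operatorname{vol}[\mathbf G]$. Let $B$ be the building of $G_w$, of dimension $n$. The group $G_w$ preserves types of vertices, so we can orient the cells invariantly. We write $C_c^\bullet$ for finitely supported complex cochains.

**Lemma 3.1.** *If $H\ne1$ is a finite $p$-subgroup of $G_w$, then $H_c^*(B^H)=0$.*

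*Proof.* By (B3), $H$ lies in the unipotent radical of a proper parabolic subgroup $P$. Choose a point $\xi$ at infinity with stabilizer $P(E_w)$. Let $\Phi(x,t)$ be the point at distance $t$ from $x$ on the ray from $x$ to $\xi$. Since $H$ fixes $\xi$, this defines a continuous map
$$\Phi:B^H\times[0,\infty)\to B^H.$$

This map is proper. Otherwise there are $x_j\in B^H$ and $t_j\to\infty$ with $\Phi(x_j,t_j)$ bounded. Recentred at these points, the rays subconverge to a geodesic line in $B^H$ with one end $\xi$. The line lies in an apartment, so the stabilizer of its other end is a parabolic subgroup $P^-$ opposite to $P$. Then $H\subset P^-\cap R_u(P)=1$, a contradiction.

Since $\Phi(\cdot,0)$ is the identity, the identity of $H_c^*(B^H)$ factors through $H_c^*(B^H\times[0,\infty))=0$. ∎

**Lemma 3.2.** *Let $\Gamma\subset G_w$ be a discrete subgroup whose finite subgroups are $p$-groups. Let $B'$ be the subcomplex of cells with nontrivial stabilizer in $\Gamma$. Then $C_c^\bullet(B')$ is acyclic.*

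*Proof.* The subcomplexes $B^\gamma$, for $1\ne\gamma\in\Gamma$, cover $B'$, and each cell lies in finitely many of them. Order $\Gamma$. The sequence
$$0\to C_c^\bullet(B')\to\bigoplus_\gamma C_c^\bullet(B^\gamma)\to\bigoplus_{\gamma<\gamma'}C_c^\bullet(B^\gamma\cap B^{\gamma'})\to\cdots$$
is exact, because for each cell it is the augmented cochain complex of a simplex. Every nonempty intersection is $B^H$ for a finite $p$-group $H\neq1$. Now apply Lemma 3.1. ∎

Put $\mathcal C^i=\bigoplus_{|a|=i}\mathcal A^{P_a}$, with $P_a\subset G_w$. The signed inclusions make $\mathcal C^\bullet$ a complex of smooth $\mathbf G(\mathbb A^w)$-modules.

Call a compact open subgroup $K\subset\mathbf G(\mathbb A^w)$ *neat* if all finite subgroups of $\mathbf G(E)\cap K$ are $p$-groups. This holds if the projection of $K$ to some place is pro-$p$.

**Proposition 3.3.** *The modules $H^i(\mathcal C^\bullet)$ are admissible. Put*
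$$\Theta(f)=\sum_i(-1)^i\operatorname{tr}(f\mid H^i(\mathcal C^\bullet)).$$
*Let $f$ be a locally constant class function on a compact open subgroup $K$, extended by zero.*

*(a) If $K$ is neat, then $\Theta(f)=(-1)^nVf(1)$.*

*(b) If $f$ vanishes on all elements of finite order in $\mathbf G(E)\cap K$, then $\Theta(f)=0$.*

*Proof.* Let $\Gamma=\mathbf G(E)\cap K$, a lattice in $G_w$. Strong approximation gives $[\mathbf G]=\Gamma\backslash(K\times G_w)$. Hence, for each finite-dimensional smooth representation $\tau$ of $K$,
$$(\mathcal C^\bullet\otimes\tau)^K\cong(C_c^\bullet(B)\otimes\tau)_\Gamma .$$

Choose a neat open normal subgroup $K^+\subset K$, with $K^+=K$ in case (a). Define $B'$ using $\Gamma\cap K^+$. It is $\Gamma$-stable. Summing over $\Gamma$-orbits of cells $b$ of type $a$ gives
$$\sum_b|\Gamma_b|^{-1}=\frac{\operatorname{vol}(\Gamma\backslash G_w)}{\operatorname{vol}P_a}<\infty.\tag{2}$$
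Cells outside $B'$ have $|\Gamma_b|\le[K:K^+]$, so they form finitely many orbits.

The complex $C_c^\bullet(B')$ is a bounded acyclic complex of projective $\mathbb C\Gamma$-modules, so it is contractible. The restriction $C_c^\bullet(B)\to C_c^\bullet(B')$ is split surjective in each degree. We may therefore compute the cohomology above using only cochains supported outside $B'$. This proves admissibility, and gives
$$\Theta(f_\tau)=\sum_{b\not\subset B'}(-1)^{|b|}\dim\tau^{\Gamma_b},$$
where the sum is over orbits. By linearity,
$$\Theta(f)=\operatorname{vol}(K)\sum_{b\not\subset B'}\frac{(-1)^{|b|}}{|\Gamma_b|}\sum_{\gamma\in\Gamma_b}f(\gamma).$$
This proves (b).

In case (a) the inner sum is $f(1)$. Tensor $C_c^\bullet(B')$ with the group von Neumann algebra of $\Gamma$. The result is acyclic, and its terms have finite von Neumann dimension by (2). Additivity of dimension [Lü, Theorem 6.7] gives $\sum_{b\subset B'}(-1)^{|b|}/|\Gamma_b|=0$. So we may sum over all orbits of cells. By (2) and (B2),
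$$\Theta(f)=f(1)\operatorname{vol}(K)\operatorname{vol}(\Gamma\backslash G_w)f_{\mathbf 1}(1)=(-1)^nVf(1).\qquad∎$$

Let $v\ne w$, and let $\pi$ be a square-integrable representation of $G_v$. Let $f'$ be a locally constant class function on a compact open subgroup of $\mathbf G(\mathbb A^{v,w})$ that is pro-$p$ at some place. Applying (a) to each term of $f_\pi$ gives
$$\Theta(f_\pi\otimes f')=(-1)^nV\,d(\pi)\,f'(1).\tag{3}$$

There is also a spectral expansion. Suppose $f=f_x\otimes f^x$, where $f_x$ has trace zero on all irreducible representations outside a finite set of supercuspidals. Let $e$ be the Bernstein idempotent of that set. Only $e\mathcal C^\bullet$ contributes to $\Theta(f)$. The space $e\mathcal A$ consists of cusp forms, so it is admissible. Taking the alternating trace on the terms of $e\mathcal C^\bullet$ gives
$$\Theta(f)=\sum_{\Pi\text{ cuspidal}}m(\Pi)\operatorname{tr}\Pi(f\otimes f_{\mathbf 1}),\tag{4}$$
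with $f_{\mathbf 1}$ placed at $w$.

Call a right $\mathcal I_w$-invariant function on $[\mathbf G]$ *harmonic* if its average over $P_a$ vanishes whenever $|a|=n-1$. The $\mathcal I_w$-fixed vectors in a cuspidal $\Pi$ with $\Pi_w=\mathrm{St}$ are harmonic.

**Lemma 3.4.** *There is a compact set $\Omega\subset[\mathbf G]$ such that every harmonic function vanishing on $\Omega$ is zero, whatever its level.*

*Proof.* Fix a neat $K$, with $\Gamma$ and $B'$ as above. Let $\Omega$ be the image of the pairs $(k,g)\in K\times G_w$ such that the chamber $g\mathcal I_w$ is not in $B'$. It is compact, since these chambers form finitely many $\Gamma$-orbits.

For fixed $k$, a harmonic function defines a linear form on $C_c^n(B)$ that kills coboundaries. If the function vanishes on $\Omega$, this form factors through $H_c^n(B')=0$. ∎

## 4. Proof of Theorem A

Keep the notation of §3, and let $G=\mathbf G\times_EE_v$ and $F=E_v$. Put $K_v=\mathcal I_v^+$. We write $\tau\to\infty$ when $\tau$ leaves every finite set of irreducible representations of $K_v$.

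**Lemma 4.1.** *There is $c>0$ such that every square-integrable $\pi$ contains an irreducible representation $\tau$ of $K_v$ with $d(\pi)\ge c\dim\tau$.*

*Proof.* Choose $\tau\subset\pi$ of least dimension. Irreducible representations of $K_v$ have $p$-power dimension, so $\dim\tau$ divides every $\dim\pi_a$. Put $D=\prod_a[P_a:K_v]$. By (1), the number $D\operatorname{vol}(K_v)d(\pi)$ is an integer multiple of $\dim\tau$. It is positive, so it is at least $\dim\tau$. ∎

**Lemma 4.2.** *If $1\ne\gamma\in K_v$, then $\operatorname{tr}\tau(\gamma)/\dim\tau\to0$ as $\tau\to\infty$.*

*Proof.* We adapt Ragozin's argument for compact Lie groups. The centre of $G(\bar F)$ has order prime to $p$. So $\gamma$ is not central, and its conjugates generate $G(\bar F)$.

The module $\operatorname{Lie}G_{\bar F}$ has zero coinvariants. Indeed, root vectors vanish in the coinvariants because of the torus action. The identity
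$$\operatorname{Ad}(u_\alpha(1))X_{-\alpha}=X_{-\alpha}+H_\alpha-X_\alpha$$
then shows that each $H_\alpha$ vanishes there. The $H_\alpha$ span the Lie algebra of the torus because $G$ is simply connected.

Hence there are conjugates $\gamma_1,\dots,\gamma_m$ of $\gamma$ with
$$\sum_i(1-\operatorname{Ad}\gamma_i)\operatorname{Lie}G_{\bar F}=\operatorname{Lie}G_{\bar F}.$$
Consider the map $G^m\to G$ given by $(g_i)\mapsto\prod g_i\gamma g_i^{-1}$. At the corresponding point, its differential has image
$$\sum_i\operatorname{Ad}(\gamma_1\cdots\gamma_{i-1})(1-\operatorname{Ad}\gamma_i)\operatorname{Lie}G_{\bar F}.$$
By induction on $m$, this equals the previous sum. The map is thus a submersion on a dense Zariski open set, whose complement has measure zero in $K_v^m$.

Let $\mu$ be the invariant probability measure on the $K_v$-conjugacy class of $\gamma$. We have shown that $\mu^{*m}\in L^1(K_v)$. It acts on $\tau$ by the scalar $(\operatorname{tr}\tau(\gamma)/\dim\tau)^m$, which tends to $0$ by the Riemann–Lebesgue lemma. ∎

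Fix a compact open subgroup $K'=\prod_{x\ne v,w}K_x$ that is pro-$p$ at one place. Fix a split place $u\neq v,w$ where $K_u$ is hyperspecial. Fix a self-adjoint, non-scalar element $h$ of the spherical Hecke algebra at $u$.

For $\lambda\in\mathbb R$, let $m(\tau,\lambda)$ be the multiplicity of $\tau$ in the space of $K'$-invariant harmonic functions on which $h$ acts by $\lambda$.

**Proposition 4.3.** *For each $\lambda$, we have $m(\tau,\lambda)=o(\dim\tau)$ as $\tau\to\infty$.*

*Proof.* In this proof, give $\mathcal I_w$ and all the $K_x$ volume one. Let $Y\subset[\mathbf G]$ be compact and stable under $K_vK'\mathcal I_w$. Let $h'$ be spherical at $u$. The trace of $1_Yh'1_Y$ on $\operatorname{Hom}_{K_v}(\tau,L^2([\mathbf G])^{K'\mathcal I_w})$ is
$$\int_Y\sum_{\gamma\in\mathbf G(E)}(f_{\tau^\vee}\otimes h'\otimes1)(g^{-1}\gamma g)\,dg,$$
where $1$ denotes the indicator function of the level at the remaining places. On a compact lift of $Y$, only a finite set of $\gamma$, independent of $\tau$, contributes. By Lemma 4.2 and dominated convergence, the trace is
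$$\big(\operatorname{vol}(Y)h'(1)+o(1)\big)\dim\tau.\tag{5}$$

Fix $\varepsilon>0$. Choose $Y\supset\Omega$ whose complement has volume less than $\varepsilon$. Put $C=K_u\cup\operatorname{supp}h$, a symmetric set. By (5) with $h'$ the unit, requiring an eigenfunction $\phi$ to vanish on $YC^2\setminus Y$ lowers the multiplicity by at most $(\varepsilon+o(1))\dim\tau$.

For such $\phi$, the function $1_Y\phi$ is again a $\lambda$-eigenfunction of $h$. On $YC$, this holds because $1_Y\phi=\phi$ on $YC^2$. Outside $YC$, both sides of the eigenvalue equation vanish. The map $\phi\mapsto1_Y\phi$ is injective by Lemma 3.4.

For polynomials $R$ we have $R(h)(1)=\int R\,d\nu$, where $\nu$ is the image of the spherical Plancherel measure under the Satake transform of $h$. By Macdonald's formula, the Plancherel measure is absolutely continuous on the compact dual torus. The Satake transform is nonconstant and analytic. So $\nu$ has compact support and no atoms.

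Choose a real polynomial $R$ with $R(\lambda)=1$ and $\int R^2d\nu<\varepsilon$. The operator $1_YR(h)^21_Y$ is positive and fixes every $1_Y\phi$. By (5),
$$m(\tau,\lambda)\le\big(\varepsilon+\varepsilon\operatorname{vol}[\mathbf G]+o(1)\big)\dim\tau.\qquad∎$$

The dual group $\hat G$ is adjoint and simple. Put $\mathfrak g=\operatorname{Lie}\hat G$. Take ${}^L\mathbf G=\hat G\rtimes\operatorname{Gal}(E'/E)$ with $E'$ minimal, so that it acts faithfully on $\mathfrak g$.

**Proposition 4.4.** *For each open $J\subset I_F$, only finitely many supercuspidal representations $\pi$ of $G_v$ have $\mathcal L(\pi)$ trivial on $J$.*

*Proof.* Consider all cuspidal $\Pi$ with $\Pi^{K'}\ne0$, $\Pi_w=\mathrm{St}$, and $\mathcal L(\Pi_v)$ trivial on $J$. By (P1) and (P2), the local systems $\operatorname{Ad}\rho_\Pi$ live on a fixed open curve and have bounded Swan conductors.

By (P3a), their irreducible constituents have the form $\mathcal V\otimes b^{\deg}$, with $\mathcal V$ in a finite list. The Frobenius eigenvalues at $w$ are those of $\mathcal L(\mathrm{St})$, which leaves finitely many possibilities for $b$. Hence there are finitely many possible Satake parameters at $u$. So the eigenvalues of $h$ on these $\Pi$ lie in a finite set $\Lambda$.

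Suppose $\pi_1,\pi_2,\dots$ are distinct nontrivial supercuspidals as in the statement. Choose $\tau_j\subset\pi_j$ by Lemma 4.1. A given $\tau$ occurs in finitely many supercuspidals, so $\tau_j\to\infty$.

If $\Pi_v=\pi_j$, then $\Pi_w\neq\mathbf 1$ by strong approximation. Thus (3), (4) and (B2) give
$$\sum_{\Pi_v=\pi_j,\ \Pi_w=\mathrm{St}}m(\Pi)\dim(\Pi^{v,w})^{K'}=\frac{V\,d(\pi_j)}{\operatorname{vol}K'}\ \ge\ \frac{cV}{\operatorname{vol}K'}\dim\tau_j .$$
The left side is at most $\sum_{\lambda\in\Lambda}m(\tau_j,\lambda)=o(\dim\tau_j)$. This is a contradiction. ∎

*Proof of Theorem A.* Let $G$ be arbitrary. We may shrink $J$ at will. By compatibility with parabolic induction, the first assertion reduces to the following claim, applied to each Levi subgroup:

*The supercuspidals with parameter trivial on $J$ have nonzero vectors fixed by one common open subgroup.*

For semisimple simply connected groups, the claim follows from Proposition 4.4 by products and Weil restriction. In general, pass to a $z$-extension, which is surjective and open on $F$-points. We may then assume that $G_{\rm der}$ is simply connected. Put $D=G/G_{\rm der}$, so that $G(F)/G_{\rm der}(F)=D(F)$.

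The restriction of a supercuspidal $\pi$ to $G_{\rm der}(F)$ is a finite sum of irreducible supercuspidals [He]. If $\mathcal L(\pi)$ is trivial on $J$, these lie in a fixed finite set. Suppose two such representations $\pi,\pi'$ share a constituent. The abelian group $D(F)$ has an eigenvector in $\operatorname{Hom}_{G_{\rm der}(F)}(\pi,\pi')$. So $\pi'\cong\pi\otimes\chi$ for a character $\chi$ of $D(F)$. By (P1), $\mathcal L(\chi)$ is trivial on $J$.

Let $F'/F$ be a finite Galois extension splitting $D$. By class field theory, $\chi\circ N_{F'/F}$ is trivial on an open subgroup depending only on $J$. The norm map is open, so the same holds for $\chi$. This proves the claim.

Every parameter is trivial on some $J$, so a fibre of $\mathcal L$ meets finitely many components $[M,\sigma]$. An unramified twist of $\sigma$ multiplies $\mathcal L(\sigma)(\mathrm{Fr})$ by a commuting element $z$ of the torus $(Z(\hat M)^{W_F})^\circ$. Prescribing the eigenvalues of the product in a faithful representation leaves finitely many $z$. The fibre therefore involves finitely many cuspidal supports, and is finite. ∎

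## 5. Proof of Theorem B

Put $\phi=\mathcal L(\pi)$. It suffices to prove:

**(D)** *There is a Weil–Deligne parameter $(\phi,N)$ whose centralizer in $\hat G_{\rm ad}$ contains no nontrivial torus.*

Indeed, the associated parameter of $W_F\times SL_2$ has semisimplification $\phi$. Its centralizer is reductive and centralizes $(\phi,N)$, so the parameter is discrete.

Condition (D) depends only on the image of $\phi$ in ${}^L(G_{\rm sc})$, and is compatible with products and Weil restriction. The constituents of the pullback of $\pi$ to $G_{\rm sc}(F)$ are square-integrable, by Casselman's criterion. By (P1), we may therefore assume $G=\mathbf G\times_EE_v$, with $\mathbf G$, $w$, $E'$ and $\mathfrak g$ as above. At split places, $T$ denotes a split maximal torus, with dual $\hat T\subset\hat G$.

### Step 1. A globalization

Choose a split place $y\neq v,w$ with large residue field $k_y$. Choose a character $\theta$ of $T(k_y)$ whose parameter sends a tame inertia generator $\sigma_y$ to an element $s\in\hat T$ with pairwise distinct root values $\alpha(s)$. View $\theta$ as a character of $\mathcal I_y$.

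At another split place $z$, let $\kappa$ be a cuspidal representation of the finite reductive quotient of a hyperspecial subgroup. Its compact induction is irreducible and supercuspidal.

Choose a finite set $S\supsetneq\{v,w,y,z\}$ outside which $\mathbf G$ has a reductive model. Let $U$ be the complement of $S$ in the curve of $E$, and let $\mathbb F_q$ be the constant field. Define $f_S$ to have components $f_\pi$, $f_{\mathbf 1}$, $f_{\theta^{-1}}$, $f_\kappa$ at $v,w,y,z$. At each other place of $S$, use the idempotent of an open pro-$p$ subgroup. Put
$$\epsilon(\Pi)=m(\Pi)\operatorname{tr}\Pi_S(f_S).$$
If $\epsilon(\Pi)\neq0$, then $\mathcal L(\Pi_v)=\phi$, $\mathcal L(\Pi_w)=\mathcal L(\mathbf 1)$, and $\Pi_y$ contains $\theta$.

By (3) and (4), the sum of $\epsilon(\Pi)$ over cuspidal $\Pi$ unramified outside $S$ is nonzero. So we can fix such a $\Pi$ with $\epsilon(\Pi)\ne0$ and
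$$\sum_{\Pi'^S\cong\Pi^S}\epsilon(\Pi')\ne0.\tag{6}$$

### Step 2. Purity and monodromy

*For every $\ell$ and $\iota$, the local system $\operatorname{Ad}\rho_\Pi$ is $\iota$-pure of weight zero, and the Zariski closure of the image of $\rho_\Pi$ contains $\hat G$.*

The representation $\Pi_y$ embeds in the principal series of a character $\tilde\theta$ extending $\theta$. Since $\Pi_y$ is unitary, $\overline{\tilde\theta}{}^{-1}$ is a Weyl conjugate of $\tilde\theta$. As $\theta$ has trivial Weyl stabilizer, $\tilde\theta$ is unitary. So all Frobenius eigenvalues at $y$ have absolute value one. By (P3b), every constituent of $\operatorname{Ad}\rho_\Pi$ has weight zero.

At $w$, the Frobenius weights on $\mathfrak g$ are even, and weight zero has multiplicity $\dim\hat T$. By Deligne's weight-monodromy theorem [De, 1.8.4], the monodromy operator $N_w$ has centralizer of dimension $\dim\hat T$. Thus $N_w$ is regular nilpotent.

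Let $\mathfrak h$ be the Lie algebra of the Zariski closure of the image. This closure is reductive, and $N_w\in\mathfrak h$. After conjugation, $\mathfrak h$ is stable under $s$. Hence
$$\mathfrak h=(\mathfrak h\cap\operatorname{Lie}\hat T)\oplus\bigoplus_{\alpha\in\Psi}\mathfrak g_\alpha$$
for a closed symmetric set of roots $\Psi$.

The group $\bigcap_{\alpha\in\Psi}\ker\alpha$ centralizes $N_w$. It is therefore trivial, since the centralizer of $N_w$ in the adjoint group $\hat G$ is unipotent. So $\Psi$ generates the root lattice. A closed symmetric set of roots contains every root in its integral span. Thus $\mathfrak h=\mathfrak g$.

### Step 3. Choice of $\ell$

Take $\ell$ large, so that $s$ has order prime to $\ell$ and the root values of its reduction $\bar s$ remain distinct.

A compact subgroup of ${}^L\mathbf G(\overline{\mathbb Q}_\ell)$ is $\hat G$-conjugate into ${}^L\mathbf G(\overline{\mathbb Z}_\ell)$. Indeed, it fixes a rational point of a building, and this point becomes conjugate to the standard hyperspecial point over a finite extension; compare [BHKT, §4].

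Whenever $\epsilon(\Pi')\ne0$, we conjugate $\rho_{\Pi'}$ so that it is integral and $\bar\rho_{\Pi'}(\sigma_y)=\bar s$. Write $\rho=\rho_\Pi$. It takes values in ${}^L\mathbf G(\mathcal O)$, where $\mathcal O$ is the ring of integers of a finite extension $L/\mathbb Q_\ell$, with maximal ideal $\lambda$. Write $\bar{\mathfrak g}=\operatorname{Ad}\bar\rho$ and $\bar U=U\times\overline{\mathbb F}_q$.

*For sufficiently large $\ell$, the following hold.*

1. *The module $\bar{\mathfrak g}$ is self-dual, and is absolutely irreducible under $\pi_1(\bar U)$.*
2. *$H^1(\bar\rho(\pi_1(\bar U)),\bar{\mathfrak g})=0$.*
3. *$H^1(\pi_1(U),\bar{\mathfrak g})=0$.*
4. *If $\epsilon(\Pi')\neq0$ and the Hecke eigenvalues of $\Pi'$ and $\Pi$ are congruent at almost all places, then $\rho_{\Pi'}$ is $\hat G$-conjugate to a lift of $\bar\rho$.*

The Hecke eigenvalues of $\Pi$ lie in a number field. By Step 2, each irreducible representation of $\hat G$ gives an absolutely irreducible compatible system over every finite extension of $E'$.

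For (1), self-duality comes from the Killing form. Apply (P3c) to $\mathfrak g$ over the composite of $E'$ with the constant extension of degree $(\dim\mathfrak g)!$. Geometric irreducibility follows by Clifford theory, since $\pi_1(U)/\pi_1(\bar U)$ is procyclic.

Statement (2) follows from [Gu, Theorem A]: a faithful irreducible module of a finite group, in characteristic $\ell$ and of dimension at most $\ell-3$, has zero $H^1$.

For (3), statement (1) shows that $H_c^*(\bar U,\bar{\mathfrak g})$ is concentrated in degree one. So $\det(1-q^{-1}\mathrm{Fr}\mid H_c^1(\bar U,\bar{\mathfrak g}))$ is the reduction of the value at $q^{-1}$ of the L-polynomial of $\operatorname{Ad}\rho$ on $U$. This value is an algebraic number independent of $\ell$. It is nonzero, because $H^1_c$ has weights at most one by Step 2 and [De]. It is therefore a unit for large $\ell$. Poincaré duality gives $H^1(\bar U,\bar{\mathfrak g})^{\mathrm{Fr}}=0$, and (3) follows by inflation-restriction.

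For (4), recall that $\mathfrak g$ occurs exactly once in the $\hat G$-module $\Lambda^2\mathfrak g$. Over $E'$, the other constituents have irreducible reduction for large $\ell$, by (P3c). Each differs from $\mathfrak g$ in some Frobenius trace, so for large $\ell$ its reduction is not $\bar{\mathfrak g}$. Hence the bracket spans the space of equivariant maps $\Lambda^2\bar{\mathfrak g}\to\bar{\mathfrak g}$.

By Chebotarev and Brauer–Nesbitt, there is a linear isomorphism $\operatorname{Ad}\bar\rho\cong\operatorname{Ad}\bar\rho_{\Pi'}$. By the preceding paragraph, a scalar multiple of it preserves the bracket. It commutes with $\bar s$, so it preserves each root line and lies in $\hat T$. This proves (4).

Fix such an $\ell$.

### Step 4. Taylor–Wiles places

*For each $j\geq1$, there is a finite set $Q$ of places of $U$ with the following properties. Each $x\in Q$ has residue cardinality $q_x\equiv1\pmod{\ell^j}$ and satisfies $\bar\rho(\mathrm{Fr}_x)=\bar s$. The restriction map*
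$$H^1(\pi_1(U\setminus Q),\bar{\mathfrak g})\to H^1(F,\bar{\mathfrak g})\tag{7}$$
*is surjective.*

Here $\mathrm{Fr}_x$ corresponds to a uniformizer $\varpi_x$, in a suitably chosen decomposition group.

Let $c$ be a cocycle representing a nonzero class in $H^1(\pi_1(U),\bar{\mathfrak g}(1))$. By statements (1) and (2) of Step 3, its restriction to $\pi_1(\bar U)\cap\ker\bar\rho$ is nonzero, and its values there span $\bar{\mathfrak g}$. Multiplying $\sigma_y$ by an element of this subgroup, we find $g\in\pi_1(\bar U)$ with
$$\bar\rho(g)=\bar s,\qquad c(g)\notin(\bar s-1)\bar{\mathfrak g}.$$
Chebotarev's theorem gives a place $x$ of the required kind at which $c$ is locally nontrivial.

Repeating this finitely often gives $Q$ such that $H^1(\pi_1(U),\bar{\mathfrak g}(1))$ injects into $\bigoplus_{x\in Q}H^1(E_x,\bar{\mathfrak g}(1))$.

A class in $H^1(\pi_1(U\setminus Q),\bar{\mathfrak g}(1))$ that is locally trivial at $Q$ is unramified there, hence zero. Poitou–Tate duality now gives the surjectivity of (7).

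### Step 5. The deformation ring

Since $H^0(\pi_1(U),\bar{\mathfrak g})=0$, the deformations of $\bar\rho$ on $\pi_1(U\setminus Q)$ are represented by a complete noetherian local $\mathcal O$-algebra $R_Q$. We impose no conditions at $S$. By statement (3) of Step 3, $R_\emptyset=\mathcal O$.

At $x\in Q$ the group $\mathbf G$ splits, and every deformation is conjugate into $\hat T$. To see this, note that it is tame, and conjugate its Frobenius into $\hat T$. Then induct on the length of the coefficient ring. The tame relation forces the off-diagonal part $X$ of an inertia generator to satisfy $\bar sX=q_x^{\pm1}X=X$, so $X=0$.

Let $\Delta$ be the maximal $\ell$-quotient of $\prod_{x\in Q}T(k_x)$. By class field theory, inertia at $Q$ defines a map $\mathcal O[\Delta]\to R_Q$ with
$$R_Q\otimes_{\mathcal O[\Delta]}\mathcal O=R_\emptyset=\mathcal O.$$
By Nakayama's lemma, this map is surjective.

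**Claim.** *For every character $\chi=(\chi_x)$ of $\Delta$, there is a cuspidal $\Pi'$ with $\epsilon(\Pi')\ne0$ such that $\rho_{\Pi'}$ defines a point of $R_Q$ above $\chi$.*

*Proof.* The function $f_S$ is a signed sum of functions $f_\tau$, for representations $\tau$ of compact open subgroups $K_S$. For each term, put
$$K=K_S\times\prod_{x\in Q}\mathcal I_x\times\prod_{x\notin S\cup Q}\mathbf G(\mathcal O_x).$$
The space $(\mathcal A\otimes\tau\otimes\chi^{-1})^K$ is cuspidal because of the place $z$, so it is finite-dimensional. It is a direct sum, over $[\mathbf G]/K$, of spaces of invariants under finite $p$-groups. A stable $\overline{\mathbb Z}_\ell$-lattice in $\tau$ therefore defines a lattice in this space whose reduction is independent of $\chi$.

The identification of the reductions respects the spherical Hecke operators outside $S\cup Q$. It also respects the commuting operators $[\mathcal I_x^+\nu(\varpi_x)\mathcal I_x^+]$, for $x\in Q$ and dominant $\nu\in X_*(T)=X^*(\hat T)$.

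Count, with multiplicity, the systems of eigenvalues that are congruent to those of $\Pi$ outside $S\cup Q$ and to $\nu(\bar s)$ at $Q$. Let $n(\chi)$ be the signed sum of these counts over the terms of $f_S$. It can be computed on the reductions, so $n(\chi)=n(1)$.

Up to powers of $q_x\equiv1$, the eigenvalues at $x\in Q$ are the values of characters in the normalized Jacquet module. Hence
$$n(\chi)=\sum_{\Pi'}\epsilon(\Pi')\prod_{x\in Q}n_x(\Pi',\chi).$$
Here $\Pi'$ is unramified and congruent to $\Pi$ outside $S\cup Q$. The integer $n_x(\Pi',\chi)$ counts the characters $\eta$ in the Jacquet module of $\Pi'_x$ that extend $\chi_x$ and satisfy $\mathcal L(\eta)(\mathrm{Fr}_x)\equiv\bar s$.

Suppose $\chi=1$. Such an $\eta$ is unramified and regular, and none of its root values is $q_x^{\pm1}$. Its principal series is therefore irreducible [Ca, §3]. So a contributing $\Pi'$ is unramified at $Q$ and has $n_x=1$. By statement (4) of Step 3 and the equality $R_\emptyset=\mathcal O$, its parameter is conjugate to $\rho$. Hence $\Pi'^S\cong\Pi^S$. Conversely, $\Pi'^S\cong\Pi^S$ implies that all $n_x=1$. Thus $n(1)$ is the nonzero sum (6).

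It follows that for every $\chi$, some $\Pi'$ contributes to $n(\chi)$. By statement (4) of Step 3, it defines a point of $R_Q$. At $x\in Q$, this point is $\hat T$-valued and, by (P1) and (P2), is a Weyl conjugate of $\mathcal L(\eta)$. Both send Frobenius to a lift of $\bar s$, which has trivial Weyl stabilizer. So they are equal, and the point lies above $\chi$. ∎

The characters $\chi$ separate the elements of $\mathcal O[\Delta]$. So $R_Q=\mathcal O[\Delta]$, and the points in the Claim separate the elements of $R_Q$. At each of these points, the semisimplified parameter at $v$ is $\phi$. The universal deformation therefore satisfies
$$\operatorname{tr}\operatorname{Ad}\rho^{\rm univ}(g)=\operatorname{tr}\operatorname{Ad}\rho(g)\qquad(g\in W_F).\tag{8}$$

### Step 6. Local rigidity

*Every continuous lift $\rho'_v:\mathrm{Gal}_F\to{}^L\mathbf G(\mathcal O)$ of $\bar\rho|_{\mathrm{Gal}_F}$ has the same adjoint traces on $W_F$ as $\rho$.*

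Fix $m$. Choose $j$ with $(1+\lambda)^{\ell^j}\subset1+\lambda^m$, and take $Q$ as in Step 4. The group $\Delta$ is a product of cyclic groups of order divisible by $\ell^j$. So for $i<m$, every $\mathcal O$-algebra map $R_Q\to\mathcal O/\lambda^i$ lifts to $\mathcal O/\lambda^{i+1}$.

Suppose $\rho_v'\bmod\lambda^i$ is the restriction of a global deformation. Lift that deformation modulo $\lambda^{i+1}$. Its restriction differs from $\rho'_v$ by a local cocycle, and by (7) we can remove this difference using a global cocycle. By induction, $\rho'_v\bmod\lambda^m$ is the restriction of a global deformation. Now (8) gives equality of traces modulo $\lambda^m$. Since $m$ is arbitrary, the assertion follows.

To finish, let $(\phi,N)$ be the Frobenius-semisimple Weil–Deligne parameter of $\rho|_{W_F}$, and let $Z$ be its centralizer in $\hat G$. For a Frobenius lift $\mathrm{Fr}$ we have $\rho(\mathrm{Fr})=\phi(\mathrm{Fr})z_0$, with $z_0\in Z^\circ$ unipotent.

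Let $z_1\in Z^\circ(L)$ be close to $1$. It commutes with $\rho(I_F)$. Keeping $\rho|_{I_F}$ and sending $\mathrm{Fr}$ to $\rho(\mathrm{Fr})z_1$ therefore defines another lift. By the assertion just proved, the eigenvalues of $\phi(\mathrm{Fr})z_0z_1$ on $\mathfrak g$ do not depend on $z_1$.

By Zariski density, the eigenvalues are constant on the whole coset $\phi(\mathrm{Fr})Z^\circ$. Since $Z^\circ$ commutes with $\phi(\mathrm{Fr})$ and acts faithfully on $\mathfrak g$, it contains no nontrivial torus. This proves (D), and hence Theorem B. ∎

## 6. Proof of Theorem C

Take $E=k(t)$, $v=0$ and $w=\infty$. Give $G(\mathcal O_x)$ volume one at all other places. Let $M$ be the space of vectors in $\operatorname{Hom}_{G_0}(\pi,\mathcal A)$ that are unramified on $\mathbb G_m$. It is an admissible $G_\infty$-module. The sum in Theorem C equals
$$\Sigma=\sum_a(-1)^{|a|}\frac{\dim M^{P_a^+}}{\operatorname{vol}P_a}.$$

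Let $P_a^{\rm un}$ be the preimage of the unipotent elements of $L_a=P_a/P_a^+$. The Alvis–Curtis dual of the regular character of $L_a$ is $|L_a|_{p'}$ times the indicator function of its unipotent elements [DM, Ch. 9]. Pairing this identity with $M^{P_a^+}$ gives
$$\sum_{a'\supset a}(-1)^{n-|a'|}[P_a:P_{a'}]\dim M^{P_{a'}^+}=\frac{\operatorname{tr}(1_{P_a^{\rm un}}\mid M)}{\operatorname{vol}\mathcal I^+}.$$
Multiply by $(-1)^{|a|}/\operatorname{vol}P_a$ and sum over $a$. Since a simplex has Euler characteristic one, we obtain
$$\Sigma=\frac{(-1)^n}{\operatorname{vol}\mathcal I^+}\sum_a(-1)^{|a|}\frac{\operatorname{tr}(1_{P_a^{\rm un}}\mid M)}{\operatorname{vol}P_a}.\tag{9}$$

We now move the unipotence condition to another place. Embed $G$ in $GL_m$ over $k$. An element of $P_a$ lies in $P_a^{\rm un}$ exactly when its characteristic polynomial is congruent to $(X-1)^m$ modulo $t^{-1}$.

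Each trace in (9) is an integral $\int_{[\mathbf G]}\sum_\gamma f(g^{-1}\gamma g)\,dg$. The component of $f$ at $0$ is a fixed compactly supported matrix coefficient of $\pi^\vee$, and all other components are supported in compact subgroups. For any such $f$, the characteristic polynomial of a contributing $\gamma$ has coefficients in $k[t^{-1}]$ of degree at most some fixed $D$.

Let $\mathcal P$ be the finite set of all monic polynomials of degree $m$ with such coefficients. Let $\mathcal P_1\subset\mathcal P$ consist of those congruent to $(X-1)^m$ modulo $t^{-1}$. Choose a place $u\neq0,\infty$ of degree greater than $D$. Reduction modulo $u$ is injective on $\mathcal P$.

Let $\omega$ be the indicator function of the elements of $G(\mathcal O_u)$ whose characteristic polynomial reduces into the image of $\mathcal P_1$. Replacing $1_{P_a^{\rm un}}\otimes1_{G(\mathcal O_u)}$ by $1_{P_a}\otimes\omega$ leaves each integrand unchanged. By (4) and (9),
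$$\Sigma=\frac{(-1)^n}{\operatorname{vol}\mathcal I^+}\,\Theta(f_\pi\otimes\omega\otimes1).$$

Write $\omega=\omega_1+\omega_2$, where $\omega_1$ is the indicator function of the elements with unipotent reduction. An element of finite order in $G(E)$ has characteristic polynomial in $k[X]$. By injectivity of reduction on $\mathcal P$, the function $\omega_2$ vanishes on it. So $\omega_2$ contributes zero, by Proposition 3.3(b).

Every unipotent element of $G(k_u)$ is conjugate into a given Sylow $p$-subgroup. Hence $\omega_1$ is the conjugation average of a class function on $\mathcal I_u^+$ taking the value $1$ at the identity. Since $\Theta$ is invariant under conjugation, (3) gives
$$\Sigma=\frac{V\,d(\pi)}{\operatorname{vol}\mathcal I^+}.$$

Finally, $V=\operatorname{vol}(\mathcal I_0^+)\operatorname{vol}(\Gamma\backslash G_\infty)$, where $\Gamma=G(k[t])\cap\mathcal I_0^+$. By the Birkhoff decomposition, the $\Gamma$-orbits of chambers are indexed by $y\in W_{\rm aff}$, with stabilizers of order $q^{\operatorname{length}(y)}$. By (2) and (B2), $\operatorname{vol}(\Gamma\backslash G_\infty)=d(\mathrm{St})^{-1}=1$. Hence $\Sigma=d(\pi)$. ∎
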